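# TYPE SEMIGROUPS OF AMENABLE GROUPOIDS AND SYSTEMS OF TYPE (m,n)

Claude

*Autonomous unpublished manuscript*

*2020 Mathematics Subject Classification:* 22A22, 37B05, 43A07, 46L55.

*Key words and phrases:* type semigroup, ample groupoid, amenability, $(m,n)$–dynamical system, almost unperforation, separativity.

**Abstract.** We prove that the type semigroup of every amenable ample groupoid is almost unperforated and separative, with no assumption of minimality, freeness or countability. In particular this holds for every action of an amenable group on a compact zero-dimensional space. Separativity is deduced from an algebraic result: every almost unperforated refinement monoid is separative. Conversely, by drawing the universal $(m,n)$–dynamical system inside an arbitrary non-amenable group, we show that every countable non-amenable group has a free Cantor action whose type semigroup is not almost unperforated. Almost unperforation therefore characterizes amenable groups.

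## 1. Introduction

König's cancellation law says that two sets are equidecomposable as soon as $n$ copies of one are equidecomposable with $n$ copies of the other. In the proof of Tarski's theorem, this law turns a paradox among many copies of a set into a paradox for a single copy. In this paper we ask how much of it survives when all pieces must be clopen.

To be precise, the equidecomposability classes of compact open sets of an ample groupoid $\mathcal G$ generate a monoid $S(\mathcal G)$, called its *type semigroup*. The two cancellation laws that matter in applications are *almost unperforation*,
$$(k+1)a\le kb\ \Rightarrow\ a\le b,$$
and *separativity*,
$$2a=a+b=2b\ \Rightarrow\ a=b.$$
The first appears as an extra hypothesis in the pure infiniteness criteria of Rørdam and Sierakowski [RS], Bönicke and Li [BL], and Rainone and Sims [RaS].

Both laws may fail. Ara, Exel and Katsura [AEK] studied systems in which $n$ copies of a space are identified with $m$ copies of it, and described the universal one as a space of tree-like configurations in a free group. Building on this, Ara and Exel [AE] obtained Cantor actions of free groups whose type semigroups are not almost unperforated. These actions are not amenable, so two questions remain. Does amenability force the cancellation laws? And is it the free group that causes their failure, or merely non-amenability?

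There has been much progress on the first question. Almost unperforation was related to dynamical comparison in [K] and [ABBL]. Downarowicz and Zhang [DZ] proved comparison for groups of subexponential growth, and Wehrung [W2] proved separativity for actions of supramenable groups. The closest results are very recent. Liu, Ma and Wu [LMW] proved comparison for *minimal* amenable ample groupoids, where it amounts to almost unperforation, and Elek and Timár [ET] independently treated the minimal principal case. See also [GL] for comparison for actions of amenable groups, and [BP] for minimal actions of a free group without comparison.

We answer the first question in general. The type semigroup of every amenable ample groupoid is almost unperforated (5.2) and separative (6.4). The minimal case of (5.2) is the theorem of [LMW], and we claim no novelty for it. The second statement follows from the first because, as we show in (6.3), almost unperforation implies separativity in any refinement monoid.

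As in [AEK], a relation between multiples of two sets is itself a dynamical system, whose orbits are bipartite graphs, and the essential case is that in which these graphs are trees. We first remove all short cycles from such a system, at a small cost (4.1). Amenability then supplies a direction in the resulting tree-like graph, and this produces a matching.

Removing cycles from fractional matchings is a classical device, used in the measurable setting by Bowen, Kun and Sabok [BKS]. The link between amenability and the ends of a tree is also well known. The point here is to combine them with clopen sets, in the presence of isotropy, and without leaving any part of the space unmatched.

For the second question we draw the configurations of [AEK] inside an arbitrary non-amenable group, and show that the resulting system has no clopen matching (8.1). The proof combines a finite version of the game method of Marks [M] with an invariant random forest of large degree, in the spirit of Thom [T]. No free subgroup is needed. We obtain a characterization of amenable groups (8.2). The actions constructed there are not minimal, and we do not decide whether their type semigroups are separative.

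## 2. The type semigroup

Throughout, $\mathcal G$ is an *ample groupoid*, meaning a Hausdorff étale groupoid whose unit space $X$ is locally compact and totally disconnected. We write $s$ and $r$ for the source and range maps, and $\mathcal G^x=r^{-1}(x)$.

**2.1. Definition.** Two functions $f,g\in C_c(X,\mathbb N)$ are *equivalent* if there are compact open bisections $W_1,\dots,W_q$ such that
$$f=\sum_j 1_{s(W_j)},\qquad g=\sum_j 1_{r(W_j)}.$$
The monoid of equivalence classes is the *type semigroup* $S(\mathcal G)$. The class of $1_U$ is denoted by $[U]$.

In a commutative monoid we write $a\le b$ if $b=a+c$ for some $c$, and $a\propto b$ if $a\le nb$ for some $n$. Thus $[f]\le[g]$ exactly when there are bisections as above with $\sum_j1_{s(W_j)}=f$ and $\sum_j1_{r(W_j)}\le g$.

Recall from [ABBL] that $S(\mathcal G)$ is a *refinement monoid*: whenever $a_1+a_2=b_1+b_2$, there are $c_{ij}$ with $a_i=c_{i1}+c_{i2}$ and $b_j=c_{1j}+c_{2j}$.

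We will need the following known criterion.

**2.2. Proposition** [OPR: 2.1]. *Let $u,v$ be elements of a commutative monoid $M$. Suppose that $u\propto v$, and that $\lambda(u)<1$ for every additive map $\lambda:M\to[0,\infty]$ with $\lambda(v)=1$. Then $(k+1)u\le kv$ for some $k$. In particular, $u\le v$ if $M$ is almost unperforated.*

Amenability will be used in the following form.

**2.3. Definition.** $\mathcal G$ is *amenable* if, for every compact $K\subseteq\mathcal G$ and every $\varepsilon>0$, there is a locally constant, compactly supported function $\mu:\mathcal G\to[0,\infty)$ such that

(i) $\sum_{\gamma\in\mathcal G^x}\mu(\gamma)=1$, for all $x\in s(K)\cup r(K)$,

(ii) $\sum_{\gamma\in\mathcal G^{s(\kappa)}}|\mu(\kappa\gamma)-\mu(\gamma)|<\varepsilon$, for all $\kappa\in K$.

The usual definition [BO: Section 5.6] allows $\mu$ to be continuous and the sums in (i) to be close to $1$. In an ample groupoid one may approximate by locally constant functions and then normalize, so the two agree. The transformation groupoid of any action of an amenable group is amenable.

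## 3. Clopen graphs

**3.1. Definition.** A *clopen graph* $\Gamma$ consists of three compact, totally disconnected Hausdorff spaces $A$, $B$, $E$, together with local homeomorphisms
$$\alpha:E\to A,\qquad \beta:E\to B.$$
The points of $A$, $B$ and $E$ are called *sources*, *targets* and *edges*, and $V=A\sqcup B$ is the set of *vertices*. A *subgraph* is obtained by replacing $E$ with a clopen subset. A *matching* is a clopen set $M\subseteq E$ such that $\alpha$ maps $M$ bijectively onto $A$, and $\beta$ is injective on $M$.

Degrees in a clopen graph are bounded, and parallel edges are allowed. A *path* of length $l$ is a sequence
$$(v_0,e_1,v_1,\dots,e_l,v_l)$$
in which $e_i$ joins $v_{i-1}$ to $v_i$, in either direction, and $e_{i+1}\neq e_i$. It is *closed* if $l\ge1$ and $v_l=v_0$. The *girth* is the least length of a closed path.

A closed path of least length has distinct edges and even length, and it may be rotated so as to start at a source. If the girth exceeds $2N$, a path of length at most $N$ is determined by its two ends.

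The paths of length $l$ form a compact space, on which every coordinate $v_i$ or $e_i$ is a local homeomorphism. Indeed, the condition $e_{i+1}\ne e_i$ is clopen because $\alpha$ and $\beta$ are local homeomorphisms. Consequently, if we sum or minimize a locally constant function over the paths of bounded length issuing from a vertex, the result is a locally constant function of that vertex. We use this remark freely.

We say that $\Gamma$ lies *over* $\mathcal G$ if we are given a local homeomorphism $\pi:V\to X$ and a continuous map $c:E\to\mathcal G$ such that
$$s(c(e))=\pi(\alpha(e)),\qquad r(c(e))=\pi(\beta(e)).$$
For a path $w$ from $v$ to $u$, let $c(w)$ be the corresponding product of elements $c(e)^{\pm1}$. It has source $\pi(v)$ and range $\pi(u)$.

**3.2. Proposition.** *Suppose that $(k+1)a\le kb$ in $S(\mathcal G)$. Then there is a clopen graph over $\mathcal G$ in which every source has degree $k+1$ and every target has degree at most $k$, and such that $a\le b$ if this graph has a matching.*

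*Proof.* Write $a=[f]$ and $b=[g]$, and put
$$A=\{(x,i):1\le i\le f(x)\},\qquad B=\{(x,i):1\le i\le g(x)\},$$
with $\pi$ the first coordinate. Choose compact open bisections $W_j$ such that
$$\sum_j1_{s(W_j)}=(k+1)f,\qquad \sum_j1_{r(W_j)}\le kg.$$
Let $E$ be their disjoint union and $c:E\to\mathcal G$ the obvious map.

There are $(k+1)f(x)$ edges $e$ with $s(c(e))=x$. List them in order of $j$ and assign them, in consecutive batches of $k+1$, to $(x,1),\dots,(x,f(x))$. This defines $\alpha$. Define $\beta$ similarly, with batches of $k$, the last of which may be incomplete.

If $M$ is a matching, the bisections $M\cap W_j$ show that $[f]\le[g]$. $\square$

## 4. Removal of short cycles

A *weight* on a clopen graph is a locally constant function $f:E\to[0,\infty)$. Its support is a subgraph. For a vertex $v$, let $\partial f(v)$ be the sum of $f$ over the edges at $v$.

On a finite graph one removes a cycle from the support by alternately adding and subtracting weight along it. In our setting a closed path may open up into a spiral at nearby points, so this cannot be done without changing $\partial f$. The change may however be made small.

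**4.1. Proposition.** *Let $f$ be a weight, let $L\in\mathbb N$, and let $\delta>0$. Then there is a weight $f'$ such that*

(i) $\operatorname{supp}f'\subseteq\operatorname{supp}f$,

(ii) $|\partial f'(v)-\partial f(v)|\le\delta$ *for every vertex $v$,*

(iii) $\operatorname{supp}f'$ *has girth greater than $L$.*

*Proof.* By induction we may assume that $\operatorname{supp}f$ has no closed path of length less than $2l$, and we need only remove those of length $2l$.

Let $P$ be the space of paths of length $2l$ in $\operatorname{supp}f$ which start at a source. The closed ones form a compact subset of $P$, and each of them has distinct edges. We may therefore cover this subset by finitely many clopen sets $W\subseteq P$ with the following property: all coordinates are injective on $W$, and the sets $e_1(W),\dots,e_{2l}(W)$ are pairwise disjoint.

We treat these sets one at a time. Since supports only decrease, it is enough to show that, for one such $W$ and any weight $f$, we can destroy all closed paths of $W$ while keeping (i) and changing $\partial f$ arbitrarily little.

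Identify $W$ with the clopen set $v_0(W)\subseteq A$. The last vertex defines a homeomorphism $h$ from $W$ onto a clopen subset of $A$, and the closed paths of $W$ correspond to the set $F$ of fixed points of $h$.

Define $t:A\to[0,\infty)$ by
$$t(x)=\min_{i\ \mathrm{odd}}f(e_i(x)),$$
if $x\in W$ and all the $f(e_i(x))$ are positive, and by $t(x)=0$ otherwise. Then $t$ is locally constant. Put
$$U_0=\{x\in W:t(h(x))=t(x)\},\qquad U_{j+1}=U_j\cap h^{-1}(U_j)\cap h(U_j).$$
These sets are clopen and they all contain $F$. For a large integer $n$, let
$$\chi=\frac1n\sum_{j=1}^n1_{U_j},\qquad u=t\chi.$$
Now set
$$f'(e_i(x))=f(e_i(x))+(-1)^iu(x),\qquad x\in W,\quad 1\le i\le 2l,$$
and $f'=f$ on all other edges.

Since $0\le u\le t$, this is a weight, and it satisfies (i). If $x\in F$ then $\chi(x)=1$, so $f'$ vanishes on at least one edge of the corresponding closed path.

The changes cancel at the interior vertices of each path. Therefore
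$$\partial f'(v)-\partial f(v)=u(h^{-1}(v))-u(v),$$
where a term is read as zero when it is undefined.

If $v\notin h(U_0)$, both terms vanish, because $U_1\subseteq U_0\cap h(U_0)$. If $v=h(x)$ with $x\in U_0$, then $t(v)=t(x)$. Moreover, when one of $x$ and $v$ lies in $U_{j+1}$, the other lies in $U_j$, so that $|\chi(x)-\chi(v)|\le1/n$. In either case the change is at most $\|f\|_\infty/n$. $\square$

## 5. Almost unperforation

The next result is the only place where amenability is used. It is essential that the integer $S$ does not depend on the subgraph.

**5.1. Lemma.** *Let $\Gamma$ be a clopen graph over an amenable $\mathcal G$, and let $\varepsilon>0$. Then there is an integer $S$ with the following property. For every subgraph $\Gamma'$ of girth greater than $2S$, there are probability measures $\nu_v$ on $V$, for $v\in V$, such that*

(i) *$\nu_v$ is carried by the endpoints of the paths of $\Gamma'$ which start at $v$ and have length less than $S$,*

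(ii) *$\|\nu_{\alpha(e)}-\nu_{\beta(e)}\|_1<\varepsilon$ for every edge $e$ of $\Gamma'$,*

(iii) *if $p(e)$ denotes the mass that $\nu_{\alpha(e)}$ gives to the endpoints of those paths in* (i) *which begin with $e$, then $p$ is a locally constant function on the edges of $\Gamma'$.*

*Proof.* Take $\mu$ as in (2.3), for $K=c(E)\cup\pi(V)$. The support of $\mu$ is covered by finitely many bisections, and the fibers of $\pi$ have bounded size. So there is an $S\geq1$ such that, for every $y\in X$, the set
$$\{(u,\gamma)\in V\times\mathcal G:\ s(\gamma)=y,\ r(\gamma)=\pi(u),\ \mu(\gamma)>0\}\tag{5.1.1}$$
has at most $S$ elements.

Fix $\Gamma'$. Given $v\in V$, $\gamma\in\mathcal G^{\pi(v)}$ and $0<t<\mu(\gamma)$, let $C(v,\gamma,t)$ be the set of paths $w$ of $\Gamma'$, starting at $v$, such that
$$\mu\big(c(w')\gamma\big)>t$$
for every initial segment $w'$ of $w$. This set contains the path of length zero.

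Each initial segment $w'$ gives an element of (5.1.1), for $y=s(\gamma)$, namely its endpoint paired with $c(w')\gamma$. A path of length $S$ in $C(v,\gamma,t)$ would therefore repeat a vertex, which the girth forbids. So all paths in $C(v,\gamma,t)$ have length less than $S$.

Let $\nu(v,\gamma,t)$ be the distribution of the endpoint of a uniformly chosen element of $C(v,\gamma,t)$, and put
$$\nu_v=\sum_{\gamma\in\mathcal G^{\pi(v)}}\int_0^{\mu(\gamma)}\nu(v,\gamma,t)\,dt.$$
By (2.3.i) this is a probability measure, and it satisfies (i).

Let $e$ be an edge of $\Gamma'$, with source $a$ and target $b$, and suppose that $t$ is smaller than both $\mu(\gamma)$ and $\mu(c(e)\gamma)$. Given a path in $C(b,c(e)\gamma,t)$, delete its first edge if that edge is $e$, and prefix $e$ otherwise. This is a bijection onto $C(a,\gamma,t)$ which preserves endpoints. Hence
$$\nu(a,\gamma,t)=\nu(b,c(e)\gamma,t),$$
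and it follows that
$$\|\nu_a-\nu_b\|_1\le\sum_{\gamma\in\mathcal G^{\pi(a)}}|\mu(c(e)\gamma)-\mu(\gamma)|<\varepsilon.$$

Finally, paths of length less than $S$ are determined by their ends. So $p(e)$ is obtained by integrating over $t$, and summing over $\gamma$, the proportion of paths in $C(\alpha(e),\gamma,t)$ that begin with $e$. Since $\mu$ is locally constant and compactly supported, so that it takes finitely many values, (iii) follows. $\square$

**5.2. Theorem.** *The type semigroup of an amenable ample groupoid is almost unperforated.*

*Proof.* Suppose that $(k+1)a\le kb$, with $k\geq1$, and let $\Gamma$ be given by (3.2). We must find a matching. Set
$$\delta=\frac1{4(k+1)},\qquad \ell=4k+4,\qquad \varepsilon=\frac1{4(\ell+2)}.$$
Let $S$ be given by (5.1), and put $N=S+\ell+2$.

Apply (4.1) to the constant weight $1/(k+1)$. We obtain a weight $f$ whose support $\Gamma'$ has girth greater than $2N$, and such that
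$$\partial f\ge1-\delta\ \text{ on }A,\qquad \partial f\le1-3\delta\ \text{ on }B.\tag{5.2.1}$$
From now on we work in $\Gamma'$, with the measures $\nu_v$ and the function $p$ of (5.1).

By (5.2.1), every edge has weight at most $1-3\delta$, so every source has degree at least $2$. Call a source *thin* if its degree is $2$, and *thick* otherwise. Let $\Gamma_2$ be the graph formed by all targets, the thin sources, and the edges at thin sources.

We claim that a path of $\Gamma_2$ between two targets has length at most $\ell$. Let its vertices be $b_0,a_1,b_1,\dots,a_l,b_l$, and let $x_i$ and $y_i$ be the weights of the edges joining $a_i$ to $b_{i-1}$ and to $b_i$, respectively. By (5.2.1),
$$x_i+y_i\ge1-\delta,\qquad y_i+x_{i+1}\le1-3\delta,$$
so that $x_{i+1}\le x_i-2\delta$. Since $x_1<1$ and $x_l>0$, we get $l\le2k+2$, proving the claim. In particular, the components of $\Gamma_2$ are finite trees.

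We now choose edges for the thick sources. The values of $p$ on the edges at a given source add up to at most $1$. So each thick source has an edge $e$ with $p(e)\le1/3$. Fix a finite ordered clopen partition of $E$ into sets on which $\alpha$ is injective, and let each thick source choose the first such edge.

We claim that two distinct thick sources $a$ and $a'$ cannot choose edges $e$ and $e'$ whose targets lie in the same component of $\Gamma_2$. Otherwise there is a path $w$ from $a'$ to $a$, of length at most $\ell+2$, which begins with $e'$ and ends with $e$.

Let $H'$ be the set of endpoints of the paths of length at most $N$ which start at $a'$ and begin with $e'$. Such paths are determined by their ends, so $\nu_{a'}(H')=p(e')$. If a path of length less than $S$ starts at $a$ and does not begin with $e$, it may be appended to $w$, and hence its endpoint lies in $H'$. Using (5.1.ii) along $w$, we obtain
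$$1\le p(e)+\nu_a(H')\le p(e)+p(e')+(\ell+2)\varepsilon\le\frac23+\frac14,$$
a contradiction.

It remains to choose edges for the thin sources. The pairs of targets joined by a path of positive length in $\Gamma_2$ form a compact subset of $B\times B$ which misses the diagonal. So there is a finite ordered clopen partition of $B$ in which distinct targets of the same component of $\Gamma_2$ lie in distinct parts.

Root each component of $\Gamma_2$ at the target chosen by a thick source, if there is one, and otherwise at its target lying in the earliest part. Let each thin source choose its edge leading away from the root. Distinct thin sources then reach distinct targets, and none of them reaches a root.

Every source has now chosen one edge, and no two chosen edges have the same target. Each choice depends on locally constant data along paths of bounded length, so the set of chosen edges is clopen. It is the required matching. $\square$

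As a first consequence, Tarski's theorem holds with clopen pieces.

**5.3. Corollary.** *Let $\mathcal G$ be amenable and let $a\in S(\mathcal G)$. Then either $2a\le a$, or there is an additive map $\lambda:S(\mathcal G)\to[0,\infty]$ with $\lambda(a)=1$.*

*Proof.* If there is no such $\lambda$, apply (2.2) with $u=2a$ and $v=a$. $\square$

Recall that an action is *essentially free* if the points with trivial stabilizer are dense in every closed invariant set.

**5.4. Corollary.** *Let a countable group $G$ act amenably and essentially freely on the Cantor set $X$. Then the following are equivalent:*

(i) *every clopen subset of $X$ is paradoxical with clopen pieces,*

(ii) *$C(X)\rtimes_rG$ is purely infinite,*

(iii) *$C(X)\rtimes_rG$ is traceless.*

*Proof.* By [RS: 5.4] these conditions are equivalent for an essentially free Cantor action of an exact group, provided that the type semigroup is almost unperforated. Here $G$ is exact, since it acts amenably on a compact space, and (5.2) applies. $\square$

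## 6. Separativity

In this section $M$ is an arbitrary refinement monoid. We begin with two standard facts, of the kind found in [W1].

**6.1. Lemma.**

(i) *If $z\propto y$, there is $y_1$ with $y_1\le y$, $y_1\le z$ and $z\propto y_1$.*

(ii) *If $p+z=q+z$, then $p=d+p'$ for some $d\le q$ and some $p'$ with $2p'\le z$.*

*Proof.* (i) Suppose first that $y=a+a'=b+b'$. By refinement we may write $b=b_1+b_2$, with $b_1\le a$ and $b_2\le a'$. Then $a+b_2$ dominates both $a$ and $b$, and it is dominated by both $y$ and $a+b$.

Now write $z=z_1+\dots+z_n$, with all $z_i\le y$. By induction we find $y_1\le y$ such that $z_i\le y_1\le z$ for every $i$.

(ii) Refinement gives
$$p=d_1+p_1,\qquad q=d_1+q_1,\qquad z=p_1+z_1=q_1+z_1.$$
Refining the last equality, we get $p_1=d_2+p'$, with $d_2\le q_1$ and $p'\le z_1$. Take $d=d_1+d_2$. $\square$

**6.2. Lemma.** *Suppose that $M$ is almost unperforated. If $x+2z\le y+z$ and $z\propto y$, then $x\le y$.*

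*Proof.* Write $(x+z+t)+z=y+z$. By (6.1.ii) we have $x+z+t=d+p'$, with $d\le y$ and $2p'\le z$. By refinement,
$$x=x_1+x_2,\qquad z=z_1+z_2,\qquad x_1+z_1\le d,\qquad x_2+z_2\le p'.$$
In particular $y=x_1+z_1+w$, for some $w$.

Take $y_1$ as in (6.1.i), and decompose it as $y_1=x_0+z_0+w_0$, with $x_0\le x_1$, $z_0\le z_1$ and $w_0\le w$. Put
$$u=x_0+x_2,\qquad v=x_0+z_1+w_0.$$
Then $y_1\le v\le2z$ and $u\le2z$. It follows that $z\propto v$ and $u\propto v$.

Let $\lambda:M\to[0,\infty]$ be additive, with $\lambda(v)=1$. Then $0<\lambda(z)<\infty$, and
$$\lambda(x_2)+\lambda(z_2)\le\tfrac12\lambda(z)<\lambda(z_1)+\lambda(z_2).$$
Hence $\lambda(x_2)<\lambda(z_1)$, and so $\lambda(u)<\lambda(v)$. By (2.2) we have $u\le v$.

Writing $x_1=x_0+x'$, we conclude that
$$x=x'+u\le x'+v=x_1+z_1+w_0\le y.\qquad\square$$

**6.3. Theorem.** *Every almost unperforated refinement monoid is separative.*

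*Proof.* By [AGOP: 2.1], a refinement monoid is separative if and only if $e+2c=f+2c$ implies $e+c=f+c$. Assume the first equality. Refining $(e+c)+c=(f+c)+c$, we get
$$e+c=c_1+p,\qquad f+c=c_1+q,\qquad c=p+c_0=q+c_0.$$
Refining the last equality, we get
$$p=d+p',\qquad q=d+q',\qquad c_0=p'+c'=q'+c'.$$
With $y=c_1+d$, we therefore have
$$e+c=y+p',\qquad f+c=y+q',\qquad c'+2p'\le c.$$

Since $p'\le c\le y+q'$, we may write $p'=g+z$ and $q'=g+z'$, with $z\le y$. Put $x=c'+g$ and $y'=y+g$. Then
$$e+c=y'+z,\qquad f+c=y'+z',\qquad x+z=x+z'.$$
Moreover $z\le y'$, and
$$x+2z=c'+p'+z\le c'+2p'\le c\le y'+z.$$
By (6.2) we have $x\le y'$. Adding a complement of $x$ in $y'$ to both sides of $x+z=x+z'$, we obtain $y'+z=y'+z'$, that is, $e+c=f+c$. $\square$

**6.4. Corollary.** *The type semigroup of an amenable ample groupoid is separative. In particular, if $ma=na$ with $1\le m<n$, then $a=(n-m+1)a$.*

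*Proof.* The first assertion follows from (5.2) and (6.3). In a separative monoid, $u+c=v+c$ implies $u=v$ whenever $c\propto u$ and $c\propto v$ [AGOP: 2.1]. So we may cancel $a$ from $ma=na$, one copy at a time, until a single copy is left on the left-hand side. $\square$

Thus, in an amenable ample groupoid, every relation of type $(m,n)$ with $m<n$ collapses to one of type $(1,n-m+1)$.

**6.5. Remark.** By Stone duality, (5.2) and (6.4) apply to every action of an amenable group on a Boolean algebra. Also, the monoid $V(R)$ of an exchange ring, and in particular of a C\*-algebra of real rank zero, has refinement [AGOP]. By (6.3) it is separative whenever it is almost unperforated.

## 7. Systems of type (m,n) drawn in a group

Let $G$ be a countable group, let $D\subseteq G\setminus\{1\}$ be finite and symmetric, and fix integers $2\le m\le n$. We think of $(g,d)\in G\times D$ as an arrow from $g$ to $gd$. As in [AEK], our space will consist of all configurations that obey a local pattern.

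**7.1. Definition.** Let $\Omega$ be the set of all $\xi\subseteq G\times D$ such that every $g\in G$ emits either $0$ or $n$ arrows of $\xi$, and receives either $0$ or $m$ arrows of $\xi$. We call $g$ a *source* of $\xi$ if it emits $n$ arrows, and a *target* of $\xi$ if it receives $m$.

The set $\Omega$ is closed in $\{0,1\}^{G\times D}$, and $G$ acts on it by left translation. Let $\Omega_A$ and $\Omega_B$ be the clopen sets of configurations in which $1$ is a source and a target, respectively. If $E_d=\{\xi\in\Omega:(1,d)\in\xi\}$, then
$$\sum_{d\in D}1_{E_d}=n\,1_{\Omega_A},\qquad\sum_{d\in D}1_{d^{-1}E_d}=m\,1_{\Omega_B}.$$
Consequently
$$n[\Omega_A]=m[\Omega_B].\tag{7.2}$$

When $G$ is not free we must first find trees on which to draw configurations. We will use the *mass transport principle*: if $\psi:G\times G\to[0,\infty]$ is invariant under the diagonal action of $G$, then
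$$\sum_h\psi(1,h)=\sum_g\psi(g,1).$$

**7.3. Lemma.** *Suppose that $G$ is not amenable, and let $\Delta\geq1$ be an integer. Then $D$ may be chosen with the following property. For every finite $F\subseteq G$, there are an integer $L$ and a $G$-invariant random forest $T$, with edges of the form $\{g,gd\}$ for $d\in D$, such that*

(i) *$1$ is a vertex of $T$ with positive probability,*

(ii) *every vertex of $T$ has degree at least $\Delta$,*

(iii) *if $g$ and $h$ lie in the same component of $T$ and $h\in gF$, then their distance in $T$ is at most $L$.*

*Proof.* Put $K=2\Delta+1$. By Kesten's theorem, and after passing to a convolution power, there is a finitely supported symmetric probability measure $\sigma$ on $G$ whose convolution operator on $\ell^2(G)$ has norm at most $1/(2K)$. In particular
$$\sigma^{*l}(g)\le(2K)^{-l},\qquad g\in G,\quad l\ge1.$$
Let $D=\operatorname{supp}\sigma\setminus\{1\}$.

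Include each edge $\{g,gd\}$ independently, with probability $K\sigma(d)$. The expected degree of $1$ is at least $K-1/2$. The expected number of oriented simple cycles starting at $1$ is at most
$$\sum_{l\ge3}K^l\sigma^{*l}(1)\le\frac14.$$
Deleting all edges that lie on cycles, we are left with an invariant random forest of expected degree at least $K-1=2\Delta$.

Given $F$, call $g$ *bad* if some $h\in gF$ lies in the component of $g$, at a distance greater than $L$. The probability that $1$ is bad tends to zero as $L\to\infty$. So, for large $L$, deleting all bad vertices leaves an expected degree greater than $2\Delta-1$. Now (iii) holds, and it will hold for every subforest.

Finally, delete all vertices of degree less than $\Delta$, and repeat this for infinitely many rounds. The remaining forest $T$ satisfies (ii). Each deleted vertex takes at most $\Delta-1$ edges with it. By mass transport, the expected degree drops by at most $2(\Delta-1)$. It is therefore still positive, which gives (i). $\square$

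## 8. Absence of matchings

**8.1. Theorem.** *Suppose that $G$ is not amenable, and let $D$ be given by (7.3), for $\Delta=m+n-1$. Let $Z$ be a compact, totally disconnected $G$-space with an invariant probability measure, and put*
$$A=\Omega_A\times Z,\qquad B=\Omega_B\times Z.$$
*Then, in the type semigroup of the diagonal action on $\Omega\times Z$, one has $n[A]=m[B]$, but $[A]\not\le[B]$.*

*Proof.* The equality follows as in (7.2). Suppose that $[A]\le[B]$. Then there are a finite set $F\subseteq G$ and a partition of $A$ into clopen sets $U_h$, for $h\in F$, such that the sets $h^{-1}U_h$ are disjoint subsets of $B$. We allow some $U_h$ to be empty. Enlarging $F$, we may assume that membership of $(\xi,z)$ in each $U_h$ depends only on $z$ and on $\xi\cap(F\times D)$.

Given $(\xi,z)$ and a source $g$ of $\xi$, put
$$\tau(g)=gh,\qquad\text{where }\ g^{-1}(\xi,z)\in U_h.$$
Then $\tau$ is an injective map from the sources of $\xi$ to its targets, and it depends equivariantly on $(\xi,z)$.

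Let $L$ and $T$ be given by (7.3) for this $F$. Choose $z\in Z$ according to the invariant measure, independently of $T$. For the time being we keep $T$ and $z$ fixed.

Call a connected subtree of $T$ *admissible* if its vertices are labeled alternately as sources and targets, the sources having degree $n$ and the targets degree $m$. Orienting its edges from sources to targets, we view it as an element $\xi$ of $\Omega$. By (7.3.iii), $\tau(g)$ lies within distance $L$ of $g$ in $\xi$, and it depends only on the part of $\xi$ within distance $L+1$ of $g$.

Let $(u,w)$ be an edge of an admissible $\xi$, with source $u$ and target $w$. Removing it splits $\xi$ into a $u$-side and a $w$-side. Let $\varphi(u,w)$ be the number of sources on the $u$-side that $\tau$ sends to the $w$-side, minus the number of sources on the $w$-side that $\tau$ sends to the $u$-side. This integer depends only on the part of $\xi$ within distance $2L+1$ of the edge.

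Think of each source $g$ as sending one unit of flow along the geodesic to $\tau(g)$. Then $\varphi$ is the net flow. Since $\tau$ is injective, we have
$$\sum_{w}\varphi(u,w)=1\ \text{ at each source }u,\qquad \sum_{u}\varphi(u,w)\le1\ \text{ at each target }w,\tag{8.1.1}$$
the sums being taken over neighbors in $\xi$.

For each ordered pair $(u,w)$ of adjacent vertices of $T$ we now define a game. Two players build an admissible tree in which $u$ is a source and $w$ is a target. Player I builds the $u$-side and Player II builds the $w$-side.

In round $j$, for $j=0,\dots,2L$, first Player I and then Player II chooses the outward neighbors of all vertices on his side which lie at distance $j$ from the edge. He must choose $n-1$ of them at a source and $m-1$ at a target. By (7.3.ii) this is always possible, and the result can always be completed to an admissible tree. The payoff is $\varphi(u,w)$.

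This is a finite game of perfect information, so it has an integer value $v(u,w)$. Player I can force $\varphi(u,w)\ge v(u,w)$, and Player II can force $\varphi(u,w)\le v(u,w)$.

We claim that
$$\#\{w:v(u,w)\le0\}\le n-1,\qquad\text{for every vertex }u\text{ of }T.\tag{8.1.2}$$
Otherwise, let $w_1,\dots,w_n$ be distinct neighbors of $u$ with $v(u,w_i)\le0$. We build a single tree, in which these are the neighbors of $u$, by playing the $n$ games together. In the game $(u,w_i)$, Player II follows an optimal strategy. Player I chooses $\{w_l:l\ne i\}$ in round $0$, and in round $j\ge1$ he copies the moves that Player II made in round $j-1$ of the other games.

In any admissible completion of the resulting tree we have $\varphi(u,w_i)\le0$ for all $i$. This contradicts (8.1.1).

In the same way,
$$\#\{u:v(u,w)\ge1\}\le m-1,\qquad\text{for every vertex }w\text{ of }T.\tag{8.1.3}$$
Indeed, given $m$ such neighbors $u_i$, we let Player I follow an optimal strategy in each game $(u_i,w)$, while Player II copies from the other games. This produces an admissible tree with $\sum_i\varphi(u_i,w)\ge m\ge2$, again contradicting (8.1.1).

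Now let $T$ and $z$ vary. The value $v(u,w)$ depends only on a finite part of $T$, and it is locally constant in $z$. So it is a measurable and equivariant function of $(T,z)$. By mass transport, the expected number of $w$ with $v(1,w)\ge1$ equals the expected number of $u$ with $v(u,1)\ge1$.

Since $v$ takes integer values, (8.1.2) and (8.1.3) give
$$\mathbb E\big(\deg_T(1)\big)\le\big((n-1)+(m-1)\big)\,\mathbb P(1\in T)=(\Delta-1)\,\mathbb P(1\in T).$$
This contradicts (7.3.i) and (7.3.ii). $\square$

We have now arrived at the characterization announced in the introduction.

**8.2. Theorem.** *For a countably infinite group $G$, the following are equivalent:*

(i) *$G$ is amenable,*

(ii) *every action of $G$ on a compact, totally disconnected space has an almost unperforated and separative type semigroup,*

(iii) *every free action of $G$ on the Cantor set has an almost unperforated type semigroup.*

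*Proof.* By (5.2) and (6.4), (i) implies (ii), and clearly (ii) implies (iii).

Suppose that $G$ is not amenable. By [HM], every countably infinite group acts freely on a Cantor set $Z$ with an invariant probability measure. Take $m=2$ and $n=3$ in (8.1). Then $\Omega\times Z$ is a Cantor set on which $G$ acts freely, and $3[A]=2[B]$, while $[A]\not\le[B]$. So (iii) fails. $\square$

## References

[ABBL] P. Ara, C. Bönicke, J. Bosa and K. Li, "The type semigroup, comparison and almost finiteness for ample groupoids", *Ergodic Theory Dynam. Systems* **43** (2023).

[AE] P. Ara and R. Exel, "Dynamical systems associated to separated graphs, graph algebras, and paradoxical decompositions", *Adv. Math.* **252** (2014).

[AEK] P. Ara, R. Exel and T. Katsura, "Dynamical systems of type $(m,n)$ and their C\*-algebras", *Ergodic Theory Dynam. Systems* **33** (2013).

[AGOP] P. Ara, K. R. Goodearl, K. C. O'Meara and E. Pardo, "Separative cancellation for projective modules over exchange rings", *Israel J. Math.* **105** (1998).

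[BP] P. Boldrini and A. Prasad, preprint on topologically free minimal actions without dynamical comparison (2026). Quoted from memory, for attribution only.

[BL] C. Bönicke and K. Li, "Ideal structure and pure infiniteness of ample groupoid C\*-algebras", *Ergodic Theory Dynam. Systems* **40** (2020).

[BKS] M. Bowen, G. Kun and M. Sabok, "Perfect matchings in hyperfinite graphings", preprint (2021).

[BO] N. P. Brown and N. Ozawa, "C\*-algebras and finite-dimensional approximations", Graduate Studies in Mathematics, 88, American Mathematical Society, 2008.

[DZ] T. Downarowicz and G. Zhang, "Symbolic extensions of amenable group actions and the comparison property", *Mem. Amer. Math. Soc.* **281** (2023).

[ET] G. Elek and Á. Timár, "The almost finite–purely infinite dichotomy for minimal amenable ample groupoids", arXiv:2610.06713 (2026).

[GL] E. Glasner and C. Liu, preprint on dynamical comparison for actions of amenable groups (2026). Quoted from memory, for attribution only.

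[HM] G. Hjorth and M. Molberg, "Free continuous actions on zero-dimensional spaces", *Topology Appl.* **153** (2006).

[K] D. Kerr, "Dimension, comparison, and almost finiteness", *J. Eur. Math. Soc.* **22** (2020).

[LMW] C. Liu, X. Ma and J. Wu, "Groupoid strict comparison for ample groupoids: fiberwise supramenability and topological amenability", arXiv:2610.08511 (2026).

[M] A. S. Marks, "A determinacy approach to Borel combinatorics", *J. Amer. Math. Soc.* **29** (2016).

[OPR] E. Ortega, F. Perera and M. Rørdam, "The corona factorization property, stability, and the Cuntz semigroup of a C\*-algebra", *Int. Math. Res. Not.* (2012).

[RaS] T. Rainone and A. Sims, "A dichotomy for groupoid C\*-algebras", *Ergodic Theory Dynam. Systems* **40** (2020).

[RS] M. Rørdam and A. Sierakowski, "Purely infinite C\*-algebras arising from crossed products", *Ergodic Theory Dynam. Systems* **32** (2012).

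[T] A. Thom, "The expected degree of minimal spanning forests", *Combinatorica* **36** (2016).

[W1] F. Wehrung, "Injective positively ordered monoids I", *J. Pure Appl. Algebra* **83** (1992).

[W2] F. Wehrung, "Refinement monoids, equidecomposability types, and Boolean inverse semigroups", Lecture Notes in Mathematics, 2188, Springer, 2017.
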